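# The Frobenius and Monodromy operators for Families over Semi-stable Curves

Claude

*Autonomous unpublished manuscript*

**Introduction**

Coleman and Iovita [CI] described Frobenius and monodromy on the first cohomology of a curve or an Abelian variety, and identified the monodromy with Grothendieck's pairing. That pairing is rational and positive. Hence $N$ is as large as the weights allow, and it has the same rank $p$-adically and $\ell$-adically. In higher degree these assertions become the monodromy-weight conjecture and Fontaine's conjecture on independence of $\ell$. We study both for varieties of any dimension fibred over a semi-stable curve. This is the setting of the Gauss–Manin coefficients of [CI2]; see also [CCDI].

Let $K$ be a finite extension of $\mathbf Q_p$, for any prime $p$, with residue field $k$. Let $\mathcal X$ and $\mathcal C$ be projective and strictly semi-stable over $\mathcal O_K$. We suppose that $\mathcal C$ is a geometrically connected curve, with singular special fibre, whose components $C_v$ and nodes $e$ are defined over $k$. Let $f:\mathcal X\to\mathcal C$ be flat of relative dimension $d$, and assume

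i) $f$ is smooth above the nodes, with fibres $S_e$;

ii) each $Y_v=f^{-1}(C_v)$ is smooth.

Every smooth projective $f$ qualifies. Write $H^i_\lambda(X)$ for the $\lambda$-adic cohomology of the geometric generic fibre if $\lambda\ne p$, and for Hyodo–Kato cohomology if $\lambda=p$. Its weights are $i-1$, $i$ and $i+1$. Its *defect* is the dimension of the kernel of $N:gr_{i+1}\to gr_{i-1}$, and the monodromy-weight conjecture says that the defect is zero.

Let $I^j_v$ be the monodromy invariants in the $j$-th cohomology of the smooth fibres over $C_v$. Let $P^j_v$ be the characteristic polynomial of Frobenius on $I^j_v$. Let $h^j$ be the dimension of the space of families $(x_v)\in\bigoplus I^j_v$ which agree over all the nodes. We will see that $P^j_v\in\mathbf Q[T]$, and that $P_v^j$ and $h^j$ are independent of $\lambda$.

**Theorem.** *Let $\lambda$ be any prime, $\lambda=p$ included.*

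*a) The defect of $H^{j+1}_\lambda(X)$ is at most $\deg\gcd_v(P^j_v)-h^j$.*

*b) All defects vanish if the full Tate conjecture holds for the products $S_e\times S_{e'}$.*

*c) Suppose that the bound in a) is zero for all $j$, or that the hypothesis of b) holds. Then the Frobenius semi-simplification of the Weil–Deligne representation $H^i_\lambda(X)$ is defined over $\mathbf Q$ and independent of $\lambda$.*

Part a) assumes nothing about the fibres. It proves the conjecture when a single component $C_v$ has no more invariants than the whole special fibre. It also proves it in degree $j+1$ when two smooth fibres over $k$-points have no common eigenvalue on $H^j$. When the defects vanish, the $p$-adic invariant cycle theorem follows [Ch]. In the situation of c), the $p$-adic étale cohomology is crystalline exactly when the $\ell$-adic cohomology is unramified.

The bound in a) never exceeds the Betti number $b_j$ of a fibre. Applying it to finite étale Galois covers of $\mathcal C$ gives a statement with no hypothesis.

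**Corollary.** *Let $\sigma$ run through the irreducible representations of $\pi_1(\mathcal C_{\bar k})$ with finite image. The monodromy-weight conjecture holds for the $\sigma$-twisted cohomology of $X$ in degree $j+1$, apart from finitely many $\sigma$, whose dimensions add up to at most $b_j$.*

The hypothesis of b) holds for Abelian fibres, by the preprint [O2] together with Milne's work (see [Mi]). We use that preprint nowhere else.

The proof needs a substitute for the rationality and positivity of Grothendieck's pairing. In Chapter II we show that André's motivated classes [A] over $\bar{\mathbf F}_p$ have rational intersection numbers, independent of $\lambda$, and satisfy the semi-definite Hodge index inequality. In Chapter I we deduce the Theorem.

Deligne proved the monodromy-weight conjecture in equal characteristic [D]. In mixed characteristic it is known for surfaces [RZ], [Mo], for $p$-adically uniformized varieties [It], for complete intersections in toric and Abelian varieties [Sch], [BKV], [W], and for hyper-Kähler varieties [IZ]. The idea of deducing it from positivity on the special fibre is M. Saito's [Sa], who assumed the standard conjectures. Rationality for specialized Hodge classes on Abelian varieties is proved in [O1], by lifting. Applying hard Lefschetz to projective bundles goes back to Bloch and Gieseker [BG], and computing monodromy groups by moments goes back to Larsen and Katz [Ka].

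We do not prove the conjecture in general. Even for the families above, the case not covered by a) and b) remains open. It would follow if numerically trivial motivated classes were known to vanish.

**Note.** Numbered statements are cited within their own chapter unless the chapter is named.

## Chapter I. The Operators

Varieties in characteristic $p$ are regarded over $\mathbf F=\bar k$. For each prime $\lambda$, $H_\lambda$ is $\lambda$-adic or crystalline cohomology. We usually omit $\lambda$ and Tate twists. We use the six operations, the trace formula, weights, the decomposition theorem and relative hard Lefschetz. These are in [D], [BBD] for $\lambda\neq p$, and in [Ab], [AC], [Ca] for $\lambda=p$. By [KM], hard Lefschetz holds for all $\lambda$, the Frobenius polynomials of a smooth projective variety are independent of $\lambda$, and its Künneth projectors are given by cycles independent of $\lambda$.

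### 1. Description of $N$

Put $Y=\coprod Y_v$ and $S=\coprod S_e$. Orient the dual graph. Let $\rho:H^j(Y)\to H^j(S)$ be the difference of the restrictions, and $\gamma:H^j(S)\to H^{j+2}(Y)$ its Poincaré transpose. The weight spectral sequence [RZ], [Mo] identifies the graded pieces of $H^{j+1}(X)$:

$$gr_j=H^j(S)/\mathrm{Im}\,\rho,\qquad gr_{j+1}=\mathrm{Ker}\,\rho/\mathrm{Im}\,\gamma,\qquad gr_{j+2}=\mathrm{Ker}(\gamma|H^j(S)).\tag{1}$$

The operator $N$ is induced by the identity of $H^j(S)$. So if $J=\mathrm{Im}\,\rho$, the defect is the dimension of $J\cap J^\perp$ in degree $j$.

The Betti numbers of $X$, $Y$ and $S$ are independent of $\lambda$. Once we know that $J$ satisfies hard Lefschetz, (1) gives

$$b_j(X)=2b_{j-1}(S)+b_j(Y)-\dim J^j-2\dim J^{j-1}-\dim J^{j-2}.$$

Thus $\dim J^j$ is independent of $\lambda$ as well.

Fix an ample class $L$ on $\mathcal X$. The decomposition theorem for $Y_v\to C_v$ gives the following.

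(A) The restrictions $r_e:H^*(Y_v)\to H^*(S_e)$, for $e\in C_v$, have a common kernel $Z$. The quotient $I_v=H^*(Y_v)/Z$ satisfies hard Lefschetz centred at $d$, and the cup product of $S_e$ is non-degenerate on it.

(B) $Z^\perp$ is the Gysin image of $H^*(S_e)$. It lies in $Z$, and $Z/Z^\perp$ satisfies hard Lefschetz centred at $d+1$.

By (A), $J$ is the image of a map of Lefschetz modules $\bigoplus I_v\to H^*(S)$, so it does satisfy hard Lefschetz. Let a subscript $0$ denote primitive parts, and put $\psi(x,y)=\int xyL^{d-j}$ on $H^j(S)$ for $j\le d$. Then $J\cap J^\perp$ is generated under $L$ by the radicals of $\psi$ on the spaces $J^j_0$.

### 2. Motivated classes

For $W$ smooth and projective of dimension $n$, and $L$ ample, the *Lefschetz form* on $H^i(W)$, $i\le n$, is $\int xyL^{n-i}$. Its inverse is a class on $W\times W$.

The *motivated classes* are the smallest system of $\mathbf Q$-subalgebras of the rings $\prod_\lambda H^{2*}_\lambda(W)(*)$ which contains the algebraic classes and these inverses, and is stable under pull-back and push-forward. They are fixed by a power of Frobenius. The projectors of the Lefschetz decomposition are motivated. Let $R$ be the ring of motivated classes on a point. In Chapter II we prove:

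**Theorem 2.1.** $R=\mathbf Q$.

**Theorem 2.2.** *If $x\in H^{2r}(W)$ is motivated and primitive, then $(-1)^r\int x^2L^{n-2r}\ge0$.*

Let $\mathcal A$ be the algebra of motivated endomorphisms of $H^j_0(S)$, and let $\dagger$ be the adjoint for $\psi$. By Theorem 2.1, every $T\in\mathcal A$ has a characteristic polynomial in $\mathbf Q[t]$, independent of $\lambda$. So the projector onto its generalized kernel is a rational polynomial in $T$. Theorem 2.2, applied to $H^j_0(S)\otimes H^j_0(S)$ on $S\times S$, says that $Tr(TT^\dagger)\ge0$.

**Lemma 2.3.** *(i) The form $\psi$ is non-degenerate on the image of any idempotent $\varepsilon\in\mathcal A$.*

*(ii) If the full Tate conjecture holds for $S\times S$, then any finite sum $\sum\mathrm{Im}\,T_i$, with $T_i\in\mathcal A$, is the image of an idempotent of $\mathcal A$.*

Here the full Tate conjecture means that, over all finite extensions of $k$, the ranks of the groups of cycles modulo numerical equivalence equal the orders of the poles of the zeta function.

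*Proof.* (i) Put $a=\varepsilon-\varepsilon^\dagger$ and $U=1-a^2=1+aa^\dagger$. Let $\pi$ be the projector onto the generalized kernel of $U$. It is self-adjoint, and

$$0=Tr(\pi U)=Tr\,\pi+Tr\big(\pi a(\pi a)^\dagger\big).$$

Hence $\pi=0$. An element $x$ of the radical of $\mathrm{Im}\,\varepsilon$ satisfies $\varepsilon x=x$ and $\varepsilon^\dagger x=0$. So $Ux=0$, and $x=0$.

(ii) Suppose $Tr(TT^\dagger)=0$. By Cauchy–Schwarz, $T$ is orthogonal to $\mathcal A$, hence to all algebraic classes on $S\times S$. By hypothesis these span the relevant generalized eigenspace of a power of Frobenius, for every $\lambda$. So $T=0$.

Now let $\pi$ be the projector onto the generalized kernel of $U=\sum T_iT_i^\dagger$. From $Tr(\pi U)=0$ we get $\pi T_i=0$ for all $i$. Therefore

$$\textstyle\sum\mathrm{Im}\,T_i\subset\mathrm{Im}(1-\pi)\subset\mathrm{Im}\,U\subset\sum\mathrm{Im}\,T_i.\qquad∎$$

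### 3. Transport along a component

**Lemma 3.1.** *If $e,e'\in C_v$, then $r_e(I^j_{v,0})$ is the image of an idempotent of $\mathcal A$, and the map $r_{e'}r_e^{-1}$ on it is motivated.*

*Proof.* Let $b$ be the Lefschetz form on $H^j(Y_v)$. Define a motivated map $G:H^j(S_e)\to H^j(Y_v)$ by $b(Gw,z)=\psi(w,r_ez)$. Its image is the $b$-orthogonal of $Z$.

A class is $b$-orthogonal to $Z^\perp$ exactly when its restriction to $S_e$ is primitive. By (B), such a class can be corrected by an element of $Z$ so as to become $b$-orthogonal to all of $Z$. Hence $g=r_eG$ has image $r_e(I^j_{v,0})$.

The map $g$ is self-adjoint, so by (A) its kernel is a complement to its image. The projector onto the image, and the inverse of $g$ there, are therefore rational polynomials in $g$. Finally $r_{e'}r_e^{-1}=r_{e'}Gg^{-1}$. ∎

In particular $P^j_v$ is rational and independent of $\lambda$. So is $h^j=\sum_v\dim I^j_v-\dim J^j$.

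### 4. Proof of the Theorem

By Lemma 3.1, $J^j_0$ is the image of a motivated map

$$\delta:\bigoplus_vI^j_{v,0}\to H^j_0(S).$$

Part b) now follows from the two parts of Lemma 2.3.

For a), fix a vertex $w$ and a spanning tree. A family $(x_v)$ with $x_w=0$ is recovered from $\delta((x_v))$ by moving outward along the tree, using the maps of Lemma 3.1. So the restriction of $\delta$ to $\bigoplus_{v\ne w}$ has a motivated left inverse. Its image $J(w)$ is therefore the image of an idempotent $\varepsilon_w\in\mathcal A$. The space $J(w)$ is stable under Frobenius, and

$$J^j_0/J(w)\cong I^j_{w,0}/\mathrm{Ker}\,\delta.$$

For each monic irreducible $\phi\in\mathbf Q[T]$, let $\pi_\phi\in\mathcal A$ be the projector onto the $\phi$-primary part for Frobenius. Choose $w(\phi)$ so that the $\phi$-primary part of $I^j_{w,0}$ is as small as possible. Then

$$\varepsilon=\sum_\phi\pi_\phi\,\varepsilon_{w(\phi)}\,\pi_\phi$$

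is an idempotent of $\mathcal A$ with image in $J^j_0$. The codimension of this image is the degree of the gcd of the Frobenius polynomials of the $I^j_{v,0}$, minus $\dim\mathrm{Ker}\,\delta$.

By Lemma 2.3, the radical of $J^j_0$ meets $\mathrm{Im}\,\varepsilon$ trivially, so this codimension bounds its dimension. Now add over the Lefschetz decomposition. A product of gcd's divides the gcd of the products, and a) follows.

In both cases of c), each $J^j_0$ is the image of one motivated idempotent for all $\lambda$. Its Frobenius polynomial is then rational and independent of $\lambda$. By (1) the same holds for each graded piece of $H^i_\lambda(X)$. Since inertia is unipotent and $N:gr_{i+1}\to gr_{i-1}$ is bijective, these polynomials determine the Frobenius semi-simplification. ∎

For the Corollary, note that finite étale covers of $\mathcal C_{\bar k}$ lift after enlarging $K$. For a connected Galois cover, the kernel of $N$ on $gr_{j+2}$ is a representation of the covering group of dimension at most $b_j$.

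## Chapter II. Rationality and Positivity

In this chapter varieties are smooth, projective and connected over $\mathbf F$ unless otherwise stated. Divisor classes have rational coefficients. Every construction is made for all $\lambda$ at once. A *polytope* is the set of rational convex combinations of finitely many elements.

The main step is to show that $1+y^2$ is a rational multiple of the square of a unit, for every $y\in R$. An infinite descent then forces $y$ to be rational.

### 1. Blocks

A *block* of degree $m$, where $m$ is even and $0<m\le\dim W$, consists of:

- a variety $W$;
- a graded algebra $\mathcal D$ of algebraic classes, containing an ample class;
- a decomposition $H^m(W)=P\oplus P'$ such that

$$\int xx'\delta=0\qquad\text{for }x\in P,\quad x'\in P'\oplus H^{<m}(W),\quad\delta\in\mathcal D.\tag{1}$$

For ample $L\in\mathcal D$, hard Lefschetz shows that

$$Q_L(x,y)=\int xy\,e^L$$

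is non-degenerate on $P$, with orthogonal $P'$.

A form on $P$ is *algebraic* if its extension by zero, to $P'$ and the other degrees, is given by an algebraic class. A *line* is a block with $\dim P=1$ whose projector onto $P$ is algebraic. On a line, $Q_L$ is algebraic, and $\kappa/Q_L\in R$ for every algebraic bilinear form $\kappa$.

The following operations preserve algebraic forms. The first two also preserve lines.

(i) *Products.* $P_1\otimes P_2$ is a block on $W_1\times W_2$, for $\mathcal D_1\otimes\mathcal D_2$. Indeed, a Künneth component of degree at most $m_1+m_2$ either has bidegree $(m_1,m_2)$ or has one degree too small.

(ii) *Projective bundles.* If the Chern classes of $E$ lie in $\mathcal D$, then $P$ is a block on $\mathbf P(E)$ for $\mathcal D[\xi]$, where $\xi=c_1(\mathcal O(1))$. This holds because the powers of $\xi$ push forward into $\mathcal D$. Likewise $P$ remains a block on the product of $W$ with any polarized variety.

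(iii) *Sums.* If $m_1=m_2=m$, then $P_1\otimes1\oplus1\otimes P_2$ is a block on $W_1\times W_2$. We may adjoin to $\mathcal D_1\otimes\mathcal D_2$ the classes $\kappa$ of any algebraic pairings between $P_1$ and $P_2$.

To check this, let $x\in P_1$, and let $a\otimes b$ be a homogeneous tensor in the complement or of lower degree. The integral in (1) against $\kappa\cdot(\delta_1\otimes\delta_2)$ is $\kappa(xa\delta_1,b\delta_2)$. It vanishes unless $\deg a=0$ and $\deg b\delta_2=m$. In that case $b\delta_2\in P_2'$ by (1), and it vanishes again. Products $\kappa\kappa'$ kill the block for reasons of degree, and they are zero if $\dim W_1>m$.

**Lemma 1.1.** *For every motivated class $x$, there are a line and an ample $L$ such that $x\otimes Q_L$ is algebraic. In particular every element of $R$ has the form $\kappa/Q_L$.*

*Proof.* By (i), the property is stable under sums, products, pull-back and push-forward. So we need only treat the inverse of the Lefschetz form on $H^m(W)$. The case $m=0$ is trivial. After multiplying $W$ by an elliptic curve, we may assume $m$ is even and positive.

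Let $U=H^0\oplus H^2\oplus\dots\oplus H^m$, of dimension $a$, with the form $\beta(x,y)=\int xy\,e^L$. The summand $\bigwedge^aH^{even}(W)$ of $H^*(W^a)$ is an orthogonal summand, stable under the product polarization. Its part of lowest degree is $\bigwedge^aU$. This is therefore a line, and its form is a rational multiple of $\det\beta$. Thus $\beta$ is non-degenerate.

By Cramer's rule, $\beta^{-1}\otimes\det\beta$ is obtained by contracting $a-1$ copies of $\beta$ with two copies of the projector onto $\bigwedge^aU$. So it is algebraic.

Compose the component of $\beta^{-1}$ in $H^m\otimes H^m$ with the Lefschetz form. The result acts on each Lefschetz summand of $H^m$ by a rational number. This number is non-zero, because $\beta$ is also non-degenerate on $H^0\oplus\dots\oplus H^{m-2}$. So the inverse of this endomorphism is a rational polynomial in it, and the lemma follows. ∎

### 2. Varying the Lefschetz form

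(i) *Small perturbations*

**Proposition 2.1.** *Consider a sum of two blocks, algebraic pairings $\kappa_1,\dots,\kappa_r$ between them, and a polytope $\Sigma$ of ample classes in $\mathcal D$. There is a fibre product of projective bundles $\pi:W'\to W_1\times W_2$, with divisor classes $M,M_1,\dots,M_r$, having the following properties. The class $L_x=L+M+\sum x_jM_j$ is ample for $L\in\Sigma$ and $|x_j|<1$. Modulo products $\kappa_i\kappa_j$,*

$$\pi_*e^{L_x}=\mu_0\,u(x_1)\cdots u(x_r)\,e^L\Big(1+\mu\sum x_j\kappa_j\Big).$$

*Here $\mu_0>0$ and $\mu\ne0$ are rational. The polynomial $u\in\mathbf Q[x]$ is even and positive on $(-1,1)$, with $u(0)=1$ and $u''(0)<0$.*

*Proof.* Let $c$ be the codimension of the $\kappa_j$. By Vandermonde, there are integers $a_1,\dots,a_c$ such that $\sum a_i\big((i+x)^c-(i-x)^c\big)$ is a non-zero multiple of $x$.

The Chern character is rationally onto the Chow ring. On a projective variety every class in $K_0$ is a vector bundle minus a trivial bundle. So for some $N>0$ there are bundles $E^\pm_{ij}$, of a common rank $e\ge2$, with Segre classes $\exp(\pm Na_i\kappa_j)$. Let $W'$ be the fibre product of their projective bundles, and put

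$$L_x=L+\eta\sum_{i,j}\big((i+x_j)\xi^+_{ij}+(i-x_j)\xi^-_{ij}\big).$$

For small rational $\eta>0$ these classes are ample. The formula follows from

$$\pi_*e^{t\xi}=\sum_h\frac{t^{e-1+h}}{(e-1+h)!}\,s_h(E),$$

with $u(x)=\prod_i(1-x^2/i^2)^{e-1}$. ∎

Now let the $\kappa_j$ be symmetric algebraic forms on a single block $P$. Apply the Proposition to $P\oplus P$, with the classes on $W\times W$ that are invariant under exchange of the factors. The diagonal copy of $P$ is a block for these classes, and it is a line if $P$ is. Its form is

$$Q_{L_x}=2\mu_0\prod u(x_j)\cdot\Big(\big(\textstyle\int_We^L\big)\,Q_L+\mu\sum x_j\kappa_j\Big).\tag{2}$$

This proves:

**Corollary 2.2.** *Let $\Sigma$ be a polytope of ample classes of a block, and $\mathcal K$ a polytope of symmetric algebraic forms. There are $\epsilon>0$, a block with the same $P$, and a polytope $\Sigma'$ of its ample classes, with the following property. For $L\in\Sigma$, $\kappa\in\mathcal K$ and rational $|t|\le\epsilon$,*

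$$Q_L+t\kappa=a\,Q_{L'},$$

*where $L'\in\Sigma'$ and $a$ is a rational number in a fixed compact subset of $(0,\infty)$. In particular $Q_L+t\kappa$ is non-degenerate.*

Call $B\subset R$ *bounded* if, on a single line, $B\subset\{\kappa/Q_L:\kappa\in\mathcal K,\ L\in\Sigma\}$ for some polytopes $\mathcal K$ and $\Sigma$. Points are bounded, by Lemma 1.1. Taking products of lines shows that finite sums, products and unions of bounded sets are bounded. Write $\epsilon B$ for $\{ty:y\in B,\ t\in\mathbf Q,\ |t|\le\epsilon\}$. Corollary 2.2 gives:

**Corollary 2.3.** *If $B$ is bounded, then for small $\epsilon$ the elements of $1+\epsilon B$ are units, and their inverses form a bounded set.*

(ii) *Tensor powers*

Fix a block with form $Q=Q_L$, and a symmetric algebraic form $Q(T\cdot,\cdot)$. After multiplying $T$ by a non-zero rational number, (2) says that $Q_{L_x}$ is a constant times $u(x)Q((1+xT)\cdot,\cdot)$. Put

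$$F_{j,a}(z_1,\dots,z_j)=\int_{-a}^au(x)^j\prod_{i=1}^j(1+xz_i)\,dx,\qquad F_{j,a}(z)=F_{j,a}(z,\dots,z).$$

Let $T_i$ denote $T$ acting on the $i$-th factor of $P^{\otimes j}$.

**Lemma 2.4.** *(i) There is a block on $P^{\otimes j}$ with ample classes $L^a$, depending affinely on $a\in(0,1)\cap\mathbf Q$, such that $Q_{L^a}$ is a fixed rational multiple of $Q^{\otimes j}(F_{j,a}(T_1,\dots,T_j)\cdot,\cdot)$.*

*(ii) For every real $\theta>0$ there are $j$ and a real $a\in(0,1)$ with $F_{j,a}(i\theta)=0$.*

*Proof.* (i) Take the $j$-th power of the block. Write $L_x$ also for the product polarization, and let $D$ be a line bundle whose class is $N\,dL_x/dx$, with $N>0$. On $\mathbf P(\mathcal O\oplus D)$ the class $L^a=L_{-a}+(2a/N)\xi$ is ample, since $L_{-a}$ and $L_a$ are. The push-forward of $e^{L^a}$ is $N^{-1}\int_{-a}^ae^{L_x}dx$.

(ii) The polynomial $F_{j,a}(z)$ is even, so $F_{j,a}(i\theta)$ is real. Since $u'(0)=0$,

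$$\lim_{j\to\infty}jF_{j,A/j}(i\theta)=\int_{-A}^Ae^{i\theta t}dt=\frac{2\sin A\theta}{\theta}.$$

The limit has opposite signs at $A=\pi/2\theta$ and $A=3\pi/2\theta$. ∎

**Corollary 2.5.** *Let $y\in R$. For rational $s$ in a compact subset of $(0,\infty)$, the elements $s+y^2$ are units, and their inverses form a bounded set.*

*Proof.* We may rescale $y$. By compactness it suffices to treat $s$ near a given $\theta^2$. Apply Lemma 2.4 to a line with $T=y$, and write $F_{j,a}(z)=(\theta^2+z^2)G(z)$.

For rational $a'$ in a compact neighbourhood of $a$, the elements $F_{j,a'}(y)$ are units with bounded inverses, by part (i). Choose $a'$ close to $a$, and $G'\in\mathbf Q[z]$ close to $G$. For all $s$ close to $\theta^2$,

$$(s+z^2)G'(z)=F_{j,a'}(z)+h(z),$$

where $h$ has degree at most $j$ and coefficients as small as we wish. Now apply Corollary 2.3 to $1+h(y)/F_{j,a'}(y)$. ∎

### 3. Square roots

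Let $\mathcal G=\mathbf Q^*\cdot(R^*)^2$, a subgroup of $R^*$. This section proves:

**Proposition 3.1.** *If $B$ is bounded, then $1+\epsilon B\subset\mathcal G$ for small $\epsilon$.*

Let $X$ have dimension $m+1$, where $m=2s$ and $s>0$ is even. Suppose $b_m(X)$ is odd. Let $A$ be a large even multiple of an ample line bundle. For smooth $H\in|A|$, let $V_H$ be the orthogonal of $H^m(X)$ in $H^m(H)$. The projector onto $V_H$ is motivated. The rank $r$ of $V_H$ is large, and it is odd because $\chi(H)$ is even.

We will construct generators of $\bigwedge^rV_H$ for two special members $H$, and compare them.

(i) *Generators of the determinant*

Let $D_0,\dots,D_s$ be line bundles such that each $D_i$ and each $A-D_i$ is very ample and separates any eight points. Put

$$\nu=\int_X\Big(\prod D_i\Big)\cdot A^{-1}\Big(\prod(A-D_i)\Big)\in R,$$

where $A^{-1}:H^{m+2}(X)\to H^m(X)$ is the inverse of multiplication by $A$.

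**Lemma 3.2.** *The $\ell$-adic geometric monodromy group of $V$ on the smooth members of $|A|$ contains $SO(V)$. If $\nu$ is a unit, there are a smooth $H$ and a motivated $\omega\in\bigwedge^rV_H$ with $(\omega,\omega)\in\mathbf Q^*\nu$.*

*Proof.* Consider the hypersurfaces $H:\sum f_ig_i=0$, with $f_i\in H^0(D_i)$ and $g_i\in H^0(A-D_i)$. On a dense open set of parameters, $H$ and $Z=\{f_0=\dots=f_s=0\}$ are smooth, with $\dim Z=s$. Let $z\in V_H$ be the projection of the class of $Z$.

The normal bundle of $Z$ in $H$ has class $\sum D_i-A$ in $K$-theory. Its top Chern class is therefore the polynomial $\big(\prod D_i-\prod(D_i-A)\big)/A$. Subtracting the square of the projection of $[Z]$ to $H^m(X)$ gives $(z,z)=\nu$. Let $V'=z^\perp\subset V_H$.

Work over a large field $\mathbf F_q$, and choose $(f_i,g_i)$ at random. Then $\#H(\mathbf F_q)$ is a sum of $\#X(\mathbf F_q)\sim q^{2s+1}$ indicator variables. Any eight of them are independent, and each has mean $q^{-1}+q^{-s-1}-q^{-s-2}$. So the eighth moment of

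$$q^{-s}\big(\#H(\mathbf F_q)-\text{mean}\big)$$

tends to the Gaussian value $105$. By weak Lefschetz and duality, on our open set this variable is the trace of Frobenius on $V'(s)$, up to $O(q^{-1/2})$.

The trace formula now shows that the geometric monodromy group has at most $105$ independent invariants in $V'^{\otimes8}$. This is the number for $O(V')$. By [GT, Thm. 1.4], a closed subgroup of an orthogonal group of dimension at least $5$, with reductive identity component and no additional invariants in degree $8$, contains the special orthogonal group. So the monodromy group contains $SO(V')$. The same computation for all sections of $A$, with mean $q^{-1}$, proves the first assertion.

The rank of $V'$ is even. By Chebotarev, there is a member $H$ whose normalized Frobenius $\Phi$ has no eigenvalue $\pm1$ on $V'$. The characteristic polynomial of $\Phi$ on $V'$ is rational and independent of $\lambda$. The skew endomorphism $\Phi-\Phi^{-1}$ is a motivated class $\varphi\in\bigwedge^2V'$. Take

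$$\omega=z\wedge\varphi^{(r-1)/2}.$$

Its square is a non-zero rational multiple of $\nu\det(\Phi-\Phi^{-1}|V')$. ∎

(ii) *Transport of the determinant*

**Lemma 3.3.** *Let $H_0,H_1\in|A|$ be smooth, and let $\omega\in\bigwedge^rV_{H_0}$ be motivated. Then there is a motivated $\omega'\in\bigwedge^rV_{H_1}$ with $(\omega',\omega')=(\omega,\omega)$.*

*Proof.* We extend $\omega$ to a class on a fibre power of a pencil, and show that an ample class carries this extension to a motivated class.

A general line through a smooth member is a Lefschetz pencil with the same monodromy as $|A|$. Indeed, a connected étale cover stays geometrically connected on the generic such line, since it has a rational point there. Passing through a general member, we may therefore suppose that $H_0$ and $H_1$ lie on such a pencil, with base locus $\Gamma$.

Let $C\to\mathbf P^1$ be the cover, of degree $n\le2$, which trivializes $\det V$. On $C$ the sheaf $V$ is lisse, with monodromy $SO(V)$. So $V$ has no invariants, while $V^{\otimes2}$ has a line of them. Since $r$ is odd, the invariants of $V^{\otimes r}$ are exactly $\bigwedge^rV$. These dimensions can be read from $L$-functions, so they are valid for $\lambda=p$ too.

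At a singular point, the family over $C$ has local equation

$$q(x_1,\dots,x_m)+x_0(x_0+t^h)=0,$$

with $q$ a non-degenerate quadratic form. This includes $p=2$ [SGA7, XV]. Blowing up points gives a semi-stable family $\mathcal H\to C$. Let $g:\mathcal H^\circ\to C$ be its smooth locus. A special fibre of $g$ is the disjoint union of the singular hypersurface minus its singular point, $h-1$ punctured cones over an odd-dimensional quadric, and a smooth affine quadric. The cones have compactly supported cohomology only in degrees $1$ and $2m$.

It follows that $R^ig_!$ is constant for $i=m-2,m-1,m+1$, and that $R^mg_!=H^m(X)\oplus V$. At a special point, $V_t$ is the orthogonal sum of a part supported on the hypersurface and the vanishing cycle, which is supported on the quadric.

Since $H^2(C,V)=0$, the inclusion of $V$ lifts to a morphism $\iota:V[-m]\to Rg_!$. Restricting to the divisor $E=\Gamma\times C\subset\mathcal H^\circ$ gives a class

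$$\alpha\in H^1(C,V^\vee)\otimes H^{m-1}(\Gamma).$$

The lift $\iota$ may be changed by $H^1(C,V^\vee)\otimes H^{m-1}(X)$. So we can arrange that $\alpha$ has coefficients in the vanishing cohomology $V_\Gamma$ of $\Gamma$.

Let $F$ be the class of a point of $C$. The Gysin image of $v\in V_\Gamma$ in $H_c^{m+1}(\mathcal H^\circ)$ vanishes on the fibres and comes from the family over $\mathbf P^1$. So it has the form $\iota(w(v))+Fy$, with $w(v)\in H^1(C,V)$ and $y\in H^{m-1}(X)$. Its restriction to $E$ is $-nFv$. Hence $y=0$ and $\alpha\circ w=-nF$.

Thus $E\cdot\iota=\iota\circ w\circ\alpha$. The class $w\circ\alpha$ lies in the one-dimensional space $H^2(C,End\,V)$, and its trace is $\pm n\dim V_\Gamma\cdot F$. We conclude that

$$E\cdot\iota=cF\cdot\iota,\qquad c=\pm\,n\dim V_\Gamma/r.\tag{3}$$

Resolve the $r$-fold fibre power of $\mathcal H$ by blowing up components of its special fibres [Ha]. We obtain a variety $\mathcal Y$, of dimension $rm+1$, containing the fibre power of $\mathcal H^\circ$. It has an ample class $\mathcal L$ which is a rational combination of the $r$ pull-backs of $E$ and of vertical divisors. Extend $\omega$ to a section of $\bigwedge^rV$, and let $a\in H^{rm}(\mathcal Y)$ be its image under $\iota^{\otimes r}$.

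Let $D$ be a component of the fibre over $t$. Then $Da$ is the Gysin image of the part $a_D\in V_t^{\otimes r}$ of $a_t$ supported on $D$. This Gysin map factors through the line $H^2(C,V^{\otimes r})$. So $Da$ is $Fa$ times the coefficient of the orthogonal projection of $a_D$ on $a_t$. At a special point that coefficient is $0$ or $1/r$.

Together with (3), this gives $\mathcal La=c'Fa$, for a rational $c'$ independent of $\lambda$. But $Fa$ is the Gysin image of $\omega$, which is motivated. So $a=c'\mathcal L^{-1}(Fa)$ is motivated. Take for $\omega'$ its restriction to the fibre $H_1^r$. ∎

**Corollary 3.4.** *If $\nu$ is a unit, then $\nu\in\mathcal G$.*

*Proof.* For the choice $D_i=A/2$ the corresponding number is rational and non-zero. By the two lemmas, every $\bigwedge^rV_H$ has a motivated generator $\omega'$ with $(\omega',\omega')\in\mathbf Q^*$. The class $\omega$ of Lemma 3.2 equals $t\omega'$, where $t=(\omega,\omega')/(\omega',\omega')\in R$. Hence $\nu\in\mathbf Q^*t^2$. ∎

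(iii) *Proof of Proposition 3.1*

Let $B$ be presented on a line $(W_1,P_1)$ of degree $s$, using $L_1\in\Sigma$ and combinations of forms $\kappa_1,\dots,\kappa_h$. We may assume $\dim W_1>s$. The $\kappa_j$ are linear forms on the line $P_1\otimes P_1$, of degree $m=2s$.

On $(\mathbf P^1\times\mathbf P^1)^s$, let $a_i,b_i$ be the classes of the rulings. The class $e=\prod(a_i-b_i)$ spans a block of degree $m$ for the polarization $\sum(a_i+b_i)$.

Apply Proposition 2.1 to the sum of these two blocks, with the pairings $\kappa_j\otimes(e,\cdot)$ and four more pairings equal to zero. Then multiply by $\mathbf P^m$ or by a quadric of dimension $m$, whichever makes $b_m$ odd. Call the result $W$, of dimension $n$. Let $L$ be its polarization at $x=0$, and put

$$E_0=\sum_{j=1}^{h+4}t_jM_j,\qquad E_i=\tau(a_i-b_i)\ \ (1\le i\le s),\qquad Z=E_0E_1\cdots E_s.$$

Here $\sigma=\sum t_j^2<1$, and $\tau>0$ is a fixed small rational number. All the classes $L\pm E_i$ are ample.

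Let $X\subset W$ be a smooth complete intersection of dimension $m+1$, cut by multiples of $L$. Take for $A$ and $D_i$ a common large multiple of $2L$ and $L+E_i$. Up to a factor in $\mathbf Q^*$,

$$\nu=\int_Wg\,L^{n-m-1}-b^{-1}(\zeta,\zeta).$$

In this formula $g$ is the polynomial defined by $Lg=\prod(L^2-E_i^2)+Z^2$, the form $b$ is the Lefschetz form on $H^m(W)$, and $\zeta(x)=\int_WxZL^{n-m-1}$.

We compute the two terms with Proposition 2.1. Put $v=\int_{W_1}e^{L_1}$. By (1), the $\kappa_j$ do not contribute to the following volume:

$$\int_We^{L+\sum z_iE_i}=\text{const}\cdot v^2\prod_ju(z_0t_j)\prod_{i\ge1}(1-\tau^2z_i^2).$$

So the first term is $v^2(\alpha_0+\alpha_1\sigma)$.

The form $\zeta$ vanishes on $P'$, again by (1). On $P$ it is a constant times the derivative of $Q_{L_x}(e,\cdot)$ at $x=0$ in the direction $(t_j)$. Since $u'(0)=0$, this derivative is a constant times $\sum t_j\kappa_j$ on $P_1\otimes P_1$, and is zero on $e$. The two summands of $P$ are orthogonal at $x=0$. Therefore

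$$\nu=v^2(\alpha_0+\alpha_1\sigma)-\beta\Big(\sum_{j\le h}t_j\kappa_j/Q_{L_1}\Big)^2,$$

where $\alpha_0,\alpha_1,\beta$ are positive rational numbers independent of $L_1$ and the $t_j$.

Fix a rational $\sigma\in(0,1)$ such that $\beta/(\alpha_0+\alpha_1\sigma)$ is a square. Given small rational $t_1,\dots,t_h$, Lagrange's theorem supplies four more $t_j$ with $\sum t_j^2=\sigma$. The number $v$ is bounded above and below on $\Sigma$. So, up to $\mathbf Q^*$, we obtain $\nu=1-y^2$ for every $y\in\epsilon B$, once $\epsilon$ is small. By Corollaries 2.3 and 3.4, $1-y^2\in\mathcal G$.

This holds for every bounded set. Finally,

$$1+y=\Big(1+\frac y2\Big)^2\Big(1-\Big(\frac y{2+y}\Big)^2\Big),$$

and by Corollary 2.3, $y/(2+y)$ lies in a small multiple of a bounded set. ∎

### 4. Proof of Theorem I.2.1

Let $y\in R$. By Proposition 3.1, $s+y^2\in\mathcal G$ for some large rational $s=s_0$. For $s,s'\in[1,s_0]$ we have

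$$\frac{s'+y^2}{s+y^2}=1+\frac{s'-s}{s+y^2}.$$

By Corollary 2.5 and Proposition 3.1, this lies in $\mathcal G$ whenever $|s'-s|$ is below a fixed bound. In finitely many steps we obtain

$$1+y^2\in\mathcal G\qquad\text{for all }y\in R.\tag{4}$$

By a theorem of Gabber, hard Lefschetz holds with $\mathbf Z_\ell$-coefficients for almost all $\ell$ (see [Su]). Crystalline components of motivated classes are fixed by the absolute Frobenius. So $R$ is a subring of the finite adèles $\mathbf A_f$.

Let $U$ be the norm one torus of $\mathbf Q(i)$, and put

$$c(y)=\frac{1+iy}{1-iy}\in U(R).$$

**Lemma 4.1.** *For every $y\in R$ there is $y'\in R$ with $c(y)\in U(\mathbf Q)\,c(y')^2$.*

*Proof.* By (4), $1+y^2=at^2$ with $a\in\mathbf Q^*$ and $t\in R^*$. The number $a$ is a norm from $\mathbf Q(i)$ at every finite place. By reciprocity and Hasse's theorem, $a=z\bar z$ with $z\in\mathbf Q(i)$. Then $w=(1+iy)/(tz)$ lies in $U(R)$, and $w^2=c(y)\bar z/z$.

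Choose $\zeta\in U(\mathbf Q)$ with argument close to that of $z$. Then $\zeta/z=b(1-i\epsilon)$, with $b,\epsilon$ rational and $\epsilon$ small. The real part of $\zeta w$ is $b(1+\epsilon y)/t$, which is a unit by Corollary 2.3.

So $i\zeta w=\alpha+i\beta$ with $\beta$ a unit. Since $(1+\alpha)(1-\alpha)=\beta^2$, the element $1+\alpha$ is a unit too. Hence $i\zeta w=c(y')$ for $y'=\beta/(1+\alpha)$. ∎

Thus $c(y)$ is infinitely $2$-divisible in the profinite group

$$U(\mathbf A_f)/U(\mathbf Q)=U(\hat{\mathbf Z})/\mu_4.$$

It follows that $c(y)=zu$, where $z\in U(\mathbf Q)$ and $u$ lies in the prime-to-$2$ part of $U(\hat{\mathbf Z})$. The group $U(\mathbf Q_2)$ is pro-$2$, so $u_2=1$. Hence the component $y_2$ is rational.

Subtracting this rational number, we may assume $y_2=0$. Then $z=1$ for every multiple $Ny$, $N\in\mathbf Q$. So $c(Ny)_\lambda$ lies in the prime-to-$2$ part of $U(\mathbf Z_\lambda)$, which is closed and does not contain $-1$. If $y_\lambda\ne0$, then $c(\lambda^{-h}y)_\lambda\to-1$ as $h\to\infty$, a contradiction. Therefore $y=0$. ∎

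### 5. Proof of Theorem I.2.2

The case $r=0$ is clear. Suppose $r>0$, and that $x$ violates the inequality.

The primitive part of $H^{2r}(W)$ is a block for $\mathbf Q[L]$. Form its sum with the block spanned by $e$ on $(\mathbf P^1\times\mathbf P^1)^r$, where $\int e^2=(-2)^r$. Let $Q$ be the form of the sum. Then $Q(x,x)$ and $Q(e,e)$ are rational numbers of opposite sign. Hence the self-adjoint operator

$$T=Q(\cdot,x)\,e+Q(\cdot,e)\,x$$

has an eigenvector $w$, after extension of scalars, with eigenvalue $i\theta$, where $\theta^2\in\mathbf Q_{>0}$.

The forms $Q$ and $Q(T\cdot,\cdot)$ are motivated. By Lemma 1.1 we may make both algebraic, by tensoring the block with a line. Rescale $T$ as in §2(ii), and take $j$ and $a$ as in Lemma 2.4(ii).

For rational $a'$ near $a$, the number $F_{j,a'}(i\theta)$ is rational and arbitrarily small. The classes $L^{a'}$ stay in a fixed polytope. By Lemma 2.4(i) and Corollary 2.2, the operator

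$$F_{j,a'}(T_1,\dots,T_j)-F_{j,a'}(i\theta)$$

is invertible on $P^{\otimes j}$. But it kills $w^{\otimes j}$. This contradiction completes the proof. ∎
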